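# Conformal spheres of prescribed mean curvature without branch points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anderson proved that every positive function on $S^2$ is, up to a normalized affine function, the mean curvature of a branched conformal immersion into $\mathbb R^3$. We prove that one can always find an embedding, and that the function need only be positive at one point. We then remove the affine term, and obtain unbranched immersions, for all positive functions satisfying the Chang–Yang index condition or a Moser-type symmetry condition. No pinching or closeness to a constant is assumed. The main tools are a proof that first Dirac eigenspinors on $S^2$ never vanish, and a compactness theorem that assumes no energy bound.

## 1. Introduction

Let $S^2\subset\mathbb R^3$ be the unit sphere, with position vector $x$ and Laplacian $\Delta=\operatorname{div}\nabla$. The mean curvature $H_F$ of an immersion $F$ is the average of its principal curvatures. Using the sum instead only rescales $F$.

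Not every function is the mean curvature of a conformal immersion of $S^2$. Ammann, Humbert and Ould Ahmedou [AHO] showed that $\int Y(H_F)\,dA_F=0$ for every conformal vector field $Y$.

### Previous results

* Anderson [An, Theorem 1.1] considers a $C^{m,\alpha}$ conformal class and a positive $H\in C^{m-1,\alpha}(S^2)$. He obtains a *branched* conformal immersion with $H_F=H+|b|+b\cdot x$ for some $b\in\mathbb R^3$. He remarks that there is no reason to expect this to hold for unbranched immersions.
* Isobe [I] and Isobe–Xu [IX] prescribe $H=1+\varepsilon h$ exactly, for *small* $\varepsilon$, under index-counting conditions on $h$.
* Xu [X1] obtains embeddings for a class of positive functions whose maximum set is topologically nontrivial but contracts in a superlevel set $\{H\ge d\}$ with $d>\frac12\max H$. See [X2] for higher dimensions.
* The compactness theorems for the associated Dirac equation in [X1], [X2] and, in dimension at least three, Li–Tang [LT] assume that the energy is below that of two bubbles.

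### New results

**Theorem 1.** *Let $m\ge1$ and $0<\alpha<1$. Let $\gamma$ be a $C^{m,\alpha}$ metric on $S^2$, and let $H\in C^{m-1,\alpha}(S^2)$ be positive at some point. Then there are $b\in\mathbb R^3$ and a $C^{m+1,\alpha}$ conformal **embedding** $F:(S^2,\gamma)\to\mathbb R^3$ with*
$$H_F=H+|b|+b\cdot x .$$
*Its image is star-shaped, and after scaling it can be taken arbitrarily $C^1$-close to a round sphere.*

The regularity and the affine term are exactly those of [An]. The remaining sign hypothesis cannot be dropped. Indeed, for round $\gamma$ and $H\equiv0$ the obstruction forces $b=0$, and there is no closed minimal surface in $\mathbb R^3$.

To remove the affine term, define $V_H:S^2\to\mathbb R^3$ by $V_H(p)=\nabla H(p)-\Delta H(p)\,p$.

**Theorem 2.** *Let $H>0$ satisfy one of the following conditions.*

*(a) $H\in C^2(S^2)$, $V_H$ has no zeros, and $\deg(V_H/|V_H|)\neq0$.*

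*(b) $H\in C^1(S^2)$ is invariant under a subgroup $\Gamma\subset O(3)$ with no common fixed point on $S^2$. An example is $H(-x)=H(x)$.*

*Then there is an **unbranched** conformal immersion $F:S^2\to\mathbb R^3$ with $H_F=H$.*

For a Morse function with $\Delta H\ne0$ at its critical points, (a) is the condition
$$\sum_{\nabla H(p)=0,\ \Delta H(p)<0}(-1)^{\operatorname{ind}p}\neq1. \tag{1.1}$$
Thus Theorem 2 is the counterpart for mean curvature of the theorems of Chang–Yang [CY], [CGY] and Moser [M] on Gauss curvature. It removes the smallness assumption from the existence result of [I] in dimension two. Embeddedness is not claimed in Theorem 2.

The proof uses the following theorem and the compactness result in Section 6.

**Theorem 3.** *For every Riemannian metric on $S^2$, the first positive Dirac eigenvalue has complex multiplicity two, and its eigenspinors have no zeros.*

**Sources of ideas.** We use the spinor representation of surfaces [F]. The first Dirac eigenvalue was linked to mean curvature by Ammann [Am] and Hijazi–Montiel [HM]. A statement analogous to Theorem 3 for planar domains appears in Ammari–Qiu [AQ]. The organization of the blow-up analysis follows the scalar theory of Schoen and Li [L], and the homotopy to an almost constant function follows [CGY]. A spectral inequality takes the place of the maximum principle. No result of [An] is used.

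## 2. Spinors

Write quaternions as $\psi=\psi_1+\psi_2j$ with $\psi_1,\psi_2\in\mathbb C$, and put $\langle\phi,\psi\rangle=\operatorname{Re}\bar\phi\psi$. In a conformal coordinate $z$, a spinor is an $\mathbb H$-valued function. Under a holomorphic change of coordinate $\tau$ it becomes $(\tau')^{1/2}\psi\circ\tau$. The Dirac operator is
$$D=-2j\bar\partial=-j\partial_1+k\partial_2 .$$
It is symmetric, commutes with right multiplication by $\mathbb H$, and anticommutes with left multiplication by $i$. For real $U$, the equation
$$D\psi=U\psi,\qquad\text{that is,}\qquad 2\bar\partial\psi_1=-U\bar\psi_2,\quad 2\bar\partial\psi_2=U\bar\psi_1, \tag{2.1}$$
is conformally invariant if $U$ transforms like $|\psi|^2$. Reflection acts by $\psi\mapsto j\psi(\bar z)$.

In a stereographic chart the round metric is $P^2|dz|^2$, where $P=2/(1+|z|^2)$. There $U$ and $|\psi|^2$ equal $P$ times the corresponding functions on $S^2$. We use the same letters on $\mathbb C$ and on $S^2$.

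On $S^2$ the operator $D$ is invertible and its first positive eigenvalue is $1$. An eigenspinor of constant length one on $S^2$ is given in the chart by $\psi_0=\sqrt2(1+\bar zj)/(1+|z|^2)$. On $\mathbb C$, the operator $D$ is inverted by
$$G\Phi=E*\Phi,\qquad E(z)=\tfrac1{2\pi}z^{-1}j .$$
The operator $G$ is symmetric.

We use standard $L^p$ and Schauder estimates for $\bar\partial$. We also use the Carleman similarity principle [MS, §2.3]: if $U\in L^\infty_{loc}$, a solution of (2.1) is locally a continuous invertible matrix times a holomorphic vector. So a nontrivial solution has isolated zeros, and is $O(|z-z_0|)$ near a zero $z_0$.

Suppose that $\psi$ has no zeros on $S^2$ and solves
$$D\psi=H|\psi|^2\psi. \tag{2.2}$$
The $\operatorname{Im}\mathbb H$-valued form $\bar\psi\,k\,dz\,\psi$ is closed because $\operatorname{Im}(\bar\psi D\psi)=0$. Its primitive $F$ is a conformal immersion with metric $|\psi|^4|dz|^2$ and unit normal $N=\psi^{-1}i\psi$. Since $\Delta F=-2H|\psi|^4N$ in the chart, $H_F=H$. If $H\in C^{m-1,\alpha}$, then $\psi\in C^{m,\alpha}$ and $F\in C^{m+1,\alpha}$. The spinor $\psi_0$ gives the unit sphere.

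The Hopf differential is a multiple of $Q\,dz^2$, where $Q=\psi_1\partial\psi_2-\psi_2\partial\psi_1$. Equation (2.1) gives $\partial|\psi|^2=\bar\psi_1\partial\psi_1+\bar\psi_2\partial\psi_2$. With $U=H|\psi|^2$, differentiation in a chart then yields
$$2\bar\partial Q=|\psi|^4\partial H, \tag{2.3}$$
and, away from the zeros of $\psi$,
$$\partial\frac{(\psi_1,\psi_2)}{|\psi|^2}=\frac{Q\,(-\bar\psi_2,\bar\psi_1)}{|\psi|^4},\qquad -\Delta\log|\psi|^2=U^2-\frac{4|Q|^2}{|\psi|^4}. \tag{2.4}$$

## 3. First eigenspinors

For a continuous $U>0$ on $S^2$, let $\lambda_1(U)$ be the first positive eigenvalue of $D\psi=\lambda U\psi$. These eigenvalues are the Dirac eigenvalues of the metric $U^2g_{S^2}$. The spectrum is symmetric about $0$, so $D^{-1}U$ has norm $1/\lambda_1(U)$ on $L^2(U\,dA)$. The Rayleigh quotient $\int U^{-1}|D\phi|^2/\int U|\phi|^2$ shows that
$$1/\max U\le\lambda_1(U)\le1/\min U .$$

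Call a function $0\le U\in L^\infty_{loc}(\mathbb C)$ **admissible** if $T\phi=G(U\phi)$ satisfies
$$\int U|T\phi|^2\le\int U|\phi|^2$$
for all bounded, compactly supported $\phi$. Then $T$ extends to a self-adjoint contraction of $L^2(U)$.

A weight on $S^2$ with $\lambda_1(U)=1$ is admissible in every stereographic chart. Admissibility is preserved by $U\mapsto\delta\, U(z_0+\delta z)$. It also passes to weak-$*$ limits of locally bounded sequences, since then $G(U_n\phi)\to G(U\phi)$ locally uniformly.

An admissible weight has linear growth:
$$\int_{B_r}U\le4\pi r. \tag{3.1}$$
To see this, put $\mu=\int_{B_r}U$. Since $j\bar z=zj$, we have $zT(1_{B_r})-T(\bar z1_{B_r})=\mu j/2\pi$. Taking norms in $L^2(B_r,U)$ gives $\mu^{3/2}/2\pi\le2r\mu^{1/2}$.

**Lemma 3.1.** *Let $U$ be admissible and positive almost everywhere. Let $\psi\not\equiv0$ solve (2.1) on $\mathbb C$, with zero set $Z$. If $f$ is holomorphic on $\mathbb C\setminus Z$ and $|f\psi|\le C/(1+|z|)$, then $f$ is constant.*

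*Proof.* Put $\phi=f\psi$ and $\tilde\phi=\bar f\psi$. Off $Z$,
$$D\phi=U\tilde\phi,\qquad D\tilde\phi=U\phi-2j\overline{f'}\psi. \tag{3.2}$$
The first equation holds across the discrete set $Z$, because $\phi$ is bounded.

By (3.1), $\int U(1+|z|)^{-2}<\infty$. So $\phi,\tilde\phi\in L^2(U)$, and $T$ acts on them by absolutely convergent integrals.

The difference $\phi-T\tilde\phi$ is entire. The average of $|T\tilde\phi|$ over $B_R$ is at most $C\int U|\tilde\phi|/(R+|z|)$, which tends to $0$ as $R\to\infty$. The average of $|\phi|$ also tends to $0$. Hence $T\tilde\phi=\phi$.

Since $|\phi|=|\tilde\phi|$ pointwise, $\|T\tilde\phi\|=\|\tilde\phi\|$. As $1-T^2\ge0$, this forces $\tilde\phi=T^2\tilde\phi=T\phi$. Thus $D\tilde\phi=U\phi$, and (3.2) gives $f'=0$. ∎

**Corollary 3.2.** *Let $U\in L^\infty(S^2)$ be positive almost everywhere and admissible in every stereographic chart. Then a nontrivial solution of $D\psi=U\psi$ on $S^2$ has no zeros, and every solution is $\psi q$ for some $q\in\mathbb H$.*

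*Proof.* In any stereographic chart, $|\psi|\le C/(1+|z|)$. If $\psi(0)=0$, then $f=1/z$ contradicts Lemma 3.1. Given another solution $\psi'$, choose $q$ so that $\psi'-\psi q$ vanishes at a point. It then vanishes identically. ∎

Applied to $\lambda_1(U)U$, this corollary and uniformization prove Theorem 3.

**Lemma 3.3.** *Let $\psi\not\equiv0$ be a continuous solution of $D\psi=|\psi|^2\psi$ on $\mathbb C$. Suppose that $U=|\psi|^2$ is admissible and that*
$$|z-z'|\min\{U(z),U(z')\}\le C\qquad\text{for }|z-z'|\le1. \tag{3.3}$$
*Then $U=2\varepsilon/(\varepsilon^2+|z-z_0|^2)$ for some $\varepsilon>0$ and $z_0\in\mathbb C$.*

*Proof.* By (2.3), $Q$ is entire. Take any closed disc of radius $1/2$, and let $z_*$ maximize $U$ on it. Then $U\le C/|z-z_*|$ on the disc. One of the concentric circles of radii $1/8$ and $3/8$ has distance at least $1/8$ from $z_*$. On the $1/32$-neighbourhood of that circle, $\psi$ and $\nabla\psi$ are bounded independently of the disc. There $|Q|\le C|\psi|\le C'$.

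By the maximum principle $Q$ is bounded, hence constant. The same inequality gives $\int U\ge c|Q|^2$ over every disc of radius $1/2$. So (3.1) forces $Q=0$.

By (2.4), the functions $w_l=\bar\psi_l/|\psi|^2$, $l=1,2$, are holomorphic off $Z$, and $|w_1|^2+|w_2|^2=1/U$. They are linearly independent. Otherwise a constant right multiplication would make $\psi_2\equiv0$, and (2.1) would give $\psi\equiv0$.

For $a\notin Z$, Lemma 3.1 applies to
$$f(z)=\frac{w_1(z)w_2(a)-w_2(z)w_1(a)}{z-a}.$$
So $f$ is a nonzero constant, and $z-a$ lies in the span of $w_1,w_2$. Using two values of $a$, we see that $w_1,w_2$ form a basis of the affine functions. Hence $1/U=A(\varepsilon^2+|z-z_0|^2)$, where $A=|w_1'|^2+|w_2'|^2$ and $\varepsilon>0$.

At $z_0$, the equation $|D\psi|^2=U^3$ reads $4A=U(z_0)$. This gives $A=1/(2\varepsilon)$. ∎

## 4. Perturbation lemmas

Write $\operatorname{av}$ for the average over $S^2$.

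**Lemma 4.1.** *Let $U_*>0$ be continuous on $S^2$, with first eigenpair $(\lambda_*,\psi_*)$. For $(q,s)=(4,4)$ or $(2,4/3)$, this pair extends to a smooth family of solutions $(\lambda_U,\psi_U)\in\mathbb R\times W^{1,s}$ of $D\psi=\lambda U\psi$, defined for real $U$ near $U_*$ in $L^q$. The two families agree near $U_*$ in $L^4$. For continuous $U$ uniformly close to $U_*$, we have $\lambda_U=\lambda_1(U)$.*

*Proof.* Allow $\lambda\in\mathbb H$, and consider the smooth map
$$(U,\psi,\lambda)\mapsto\Big(D\psi-U\psi\lambda,\ \int U_*\bar\psi_*(\psi-\psi_*)\Big)\in L^s\times\mathbb H .$$
By Corollary 3.2, $D-\lambda_*U_*$ has kernel $\psi_*\mathbb H$. Its range is therefore $\{\Phi:\int\bar\psi_*\Phi=0\}$. So the derivative in $(\psi,\lambda)$ is invertible, and the implicit function theorem gives existence and local uniqueness.

The number $\int\bar\psi D\psi=(\int U|\psi|^2)\lambda$ is real, so $\lambda$ is real. The last assertion follows from the min–max principle and the simplicity of $\lambda_*$ over $\mathbb H$. ∎

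Put $\rho(U)=|\psi_U|^2/\operatorname{av}|\psi_U|^2$. Near $U_*$ this map is smooth from $L^4$ to $C^0$, and from $L^2$ to $L^2$.

Take $U_*=1$ and $U=1+tv$ with $v$ smooth. Then $Q=O(t)$ in $L^4$, so (2.4) gives, on $S^2$,
$$1-\Delta\log\rho=\lambda_U^2U^2+O(t^2).$$
Differentiating, and using density, we obtain
$$d\rho(1)=I-L,\qquad Lv:=v-2(-\Delta)^{-1}(v-\operatorname{av}v). \tag{4.1}$$
The kernel of $L$ consists of the linear functions. Its range is $\{g:\operatorname{av}(gx)=0\}$.

**Lemma 4.2.** *There is a continuous map $\beta$ from a neighbourhood of $0$ in $L^4(S^2)$ to $\mathbb R^3$ such that*
$$\beta(g)=3\operatorname{av}(gx)+O(\|g\|_{L^2}^2). \tag{4.2}$$
*If $g$ is Hölder continuous and $\beta(g)=0$, then $1+g$ is the mean curvature of a conformal embedding. This embedding tends in $C^1$ to a standard one as $\|g\|_{L^4}\to0$.*

*Proof.* We solve
$$1+v=(1+g-\beta\cdot x)\,\rho(1+v),\qquad \operatorname{av}(vx)=0,$$
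for $(v,\beta)\in L^4\times\mathbb R^3$. The linearization at the origin is $(v,\beta)\mapsto Lv+\beta\cdot x$, so the implicit function theorem applies. With $r=\rho(1+v)-1$, the equation is
$$Lv+\beta\cdot x=g+\big(r-(I-L)v\big)+(g-\beta\cdot x)r. \tag{4.3}$$
Here $\|r\|_\infty$ is small, $\|r\|_2\le C\|v\|_2$, and $\|r-(I-L)v\|_2\le C\|v\|_2^2$. Absorbing small terms gives $\|v\|_2+|\beta|\le C\|g\|_2$. Integrating (4.3) against $x$ now gives (4.2).

If $\beta=0$, the positive multiple $\psi$ of $\psi_{1+v}$ with $|\psi|^2=\lambda_{1+v}\rho(1+v)$ solves (2.2) with $H=1+g$. It is uniformly close to $\psi_0$. So $F$ is $C^1$-close to a standard embedding, and is itself an embedding. ∎

Let $\tau_{p,\varepsilon}$ be the Möbius map $z\mapsto\varepsilon z$ in the stereographic chart centred at $p$. Put
$$\mathcal B_{p,\varepsilon}(h)=\operatorname{av}\big((h\circ\tau_{p,\varepsilon})\,x\big),\qquad \sigma=\varepsilon^2\log(1/\varepsilon).$$
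In that chart, with $\mathbb R^3=T_pS^2\oplus\mathbb Rp$,
$$\operatorname{av}(h\circ\tau_{p,\varepsilon})=\frac1\pi\int_{\mathbb C}\frac{\varepsilon^2h}{(\varepsilon^2+|z|^2)^2},\qquad 
\mathcal B_{p,\varepsilon}(h)=\frac1\pi\int_{\mathbb C}\frac{\varepsilon^2\,(2\varepsilon z,\ \varepsilon^2-|z|^2)\,h}{(\varepsilon^2+|z|^2)^3}. \tag{4.4}$$
Differentiating the first formula gives
$$\varepsilon\,\partial_\varepsilon\operatorname{av}(h\circ\tau_{p,\varepsilon})=-2\,\mathcal B_{p,\varepsilon}(h)\cdot p. \tag{4.5}$$
For $h\in C^2$, insert the Taylor expansion of $h$ at $0$ into the second formula, and recall that $P(0)=2$. The tangential and normal components satisfy, uniformly in $p$ as $\varepsilon\to0$,
$$\mathcal B_{p,\varepsilon}(h)^\top=\varepsilon\nabla h(p)+O(\varepsilon^2),\qquad \mathcal B_{p,\varepsilon}(h)\cdot p=-2\sigma\big(\Delta h(p)+o(1)\big). \tag{4.6}$$

## 5. Proof of Theorem 1

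We use a Möbius map to make the prescribed function almost constant in $L^4$, and then choose $b$ so that $\beta$ vanishes. Since $H$ may be only Hölder continuous, the centre and the scale must be chosen with care.

By uniformization there is a conformal $C^{m+1,\alpha}$ diffeomorphism $X$ from the round sphere to $(S^2,\gamma)$. Put
$$h=H\circ X,\qquad h_b=h+|b|+b\cdot X .$$
It suffices to realize some $h_b$ by a conformal embedding of the round sphere.

**The centre.** Choose $p_0$ with $h(p_0)>0$. Let $p$ minimize $h-A\,X(p_0)\cdot X$. For large $A$ the point $p$ is close to $p_0$, so $h(p)>0$. Fix such an $A$ and put
$$\nu=X(p),\qquad b_0=-AX(p_0)-\nu,\qquad e=1-\nu\cdot X,\qquad f=h_{b_0}-h_{b_0}(p).$$
Then $f\ge e\ge0$ and $f(p)=0$. The $C^2$ function $e$ has a nondegenerate minimum at $p$.

**The scale.** Write $\tau=\tau_{p,\varepsilon}$, $\mathcal B=\mathcal B_{p,\varepsilon}$ and $M(\varepsilon)=\operatorname{av}(f\circ\tau)$. By (4.4),
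$$C^{-1}\sigma\le M\le C\varepsilon^\alpha .$$
For every $\delta>0$ we also have $\operatorname{av}(f^2\circ\tau)\le\delta M+C_\delta\varepsilon^2$. Hence $\operatorname{av}(f^2\circ\tau)=o(M)$.

There is a sequence $\varepsilon\to0$ along which $\varepsilon M'\ge\alpha M/2$, since otherwise $M\ge C^{-1}\varepsilon^{\alpha/2}$ near $0$. We restrict to this sequence. By (4.5) and $f\ge0$, the vector $v_*=-\mathcal B(f)/M$ satisfies
$$|v_*|\le1,\qquad v_*\cdot p\ge\alpha/4 .$$

**The affine term.** For $v\in\mathbb R^3$ with $|v-v_*|\le\alpha/8$, define $s>0$ and $y\perp\nu$ by
$$2\sigma s\,\Delta e(p)=M\,v\cdot p,\qquad \varepsilon\nabla(y\cdot X)(p)=Mv^\top .$$
This is possible because $dX_p$ is invertible. We have $s\le CM/\sigma$ and $|y|\le CM/\varepsilon$.

Put $b=b_0+s\nu+y$ and $c=h_b(p)$. Then
$$c=h(p)+|b|+b\cdot\nu\ge\max\{h(p),\ |s\nu+y|-2|b_0|\}\ge C^{-1}(1+s+|y|). \tag{5.1}$$
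We can write $h_b\circ\tau=c(1+g)$, where
$$g=c^{-1}(f-se+y\cdot X)\circ\tau .$$
The functions $f$, $e$ and $y\cdot X$ vanish at $p$. So (5.1) shows that $\|g\|_{L^4}\to0$, uniformly in $v$. By (4.4) and (5.1),
$$c\|g\|_2^2\le\frac Cc\Big(\operatorname{av}(f^2\circ\tau)+s^2\varepsilon^2+|y|^2\sigma\Big)\le o(M)+Cs\varepsilon^2+C|y|\sigma=o(M).$$
By (4.6), applied to $e$ and to the components of $X$,
$$c\operatorname{av}(gx)=\mathcal B(f-se+y\cdot X)=M(v-v_*)+o(M).$$
Now (4.2) gives
$$\frac{c\,\beta(g)}{3M}=v-v_*+o(1),$$
uniformly in $v$. For small $\varepsilon$, the continuous map $v\mapsto v-c\beta(g)/(3M)$ therefore sends the ball $|v-v_*|\le\alpha/8$ into itself. At a Brouwer fixed point, $\beta(g)=0$.

Lemma 4.2 provides a conformal embedding $\tilde F$ with mean curvature $1+g$. It is $C^1$-close to a standard embedding, so its image is star-shaped. The required embedding is $F=c^{-1}\tilde F\circ\tau^{-1}\circ X^{-1}$. It is $C^{m+1,\alpha}$ by Section 2. ∎

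## 6. Compactness without an energy bound

Let $H>0$. Call a nowhere vanishing solution of (2.2) on $S^2$ **principal** if $\lambda_1(H|\psi|^2)=1$.

**Theorem 4.** *Let $H_n\to H>0$ in $C^1(S^2)$, and let $\psi_n$ be principal solutions for $H_n$. Along a subsequence, one of the following holds.*

*(i) The $\psi_n$ converge uniformly to a nowhere vanishing spinor.*

*(ii) There are $p_n\to p$ and $\varepsilon_n\to0$ such that, in the stereographic chart centred at $p_n$,*
$$|\psi_n(z)|^2=\frac{1+o(1)}{H(p)}\,\frac{2\varepsilon_n}{\varepsilon_n^2+|z|^2}\qquad\text{uniformly on }\mathbb C. \tag{6.1}$$

*If moreover $H_n=c_n+t_nh_n$, with constants $c_n\in\mathbb R$, $t_n>0$ and with $h_n\to h$ in $C^2$, then (ii) implies $V_h(p)=0$.*

In particular, the areas $\int|\psi_n|^4$ are bounded. In this section we pass to subsequences freely.

### 6.1 Isolated peaks

Consider solutions $\psi_n$ of (2.2) on $\mathbb C$, where $H_n\to H_\infty>0$ in $C^1_{loc}$ and each $U_n=H_n|\psi_n|^2$ is admissible. Call $z_*$ an **isolated peak** if there are $z_n\to z_*$ such that $U_n(z_n)=:2/\varepsilon_n\to\infty$ and
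$$U_n(z)\le\min\{U_n(z_n),\ C/|z-z_n|\}$$
on a fixed neighbourhood of $z_*$.

**Proposition 6.1.** *If $z_*$ is an isolated peak, then along a subsequence:*

*(a) $|\psi_n|\le C\big(\sqrt{\varepsilon_n}/(\varepsilon_n+|z-z_n|)+1\big)$ near $z_*$;*

*(b) $U_n\to0$ in $L^1_{loc}(\mathbb C\setminus\{z_*\})$;*

*(c) no further subsequence has a second isolated peak.*

*Proof.* After translations and a fixed dilation, $z_n=0$ and the peak bounds hold on $\bar B_2$. We usually drop the index $n$.

By elliptic estimates and Lemma 3.3, the spinors $\sqrt\varepsilon\,\psi(\varepsilon\,\cdot)$ converge locally uniformly to a solution $\Psi$ of $D\Psi=P\Psi$ with $H_\infty(0)|\Psi|^2=P$. Liouville's theorem gives $\Psi=G(P\Psi)$. Since $|z||\Psi|$ has a nonzero limit at infinity,
$$a:=\int_{\mathbb C}P\Psi\ne0 .$$

By scaling, we can fix $\eta>0$ such that
$$\frac\eta{2\pi}\int_{\mathbb C}\frac{|\zeta|^{-1-s}}{|z-\zeta|}\,dA(\zeta)\le\frac12|z|^{-s}\qquad\text{for }s=\tfrac14,\tfrac34 .$$
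Put $R=4/\eta$. In Steps 1–3 we assume that
$$|z|\,U(z)\le\eta\qquad\text{for }R\varepsilon\le|z|\le1. \tag{6.2}$$
Step 4 shows that this assumption always holds.

**Step 1: the pointwise bound.** On $B_1$, the Cauchy–Pompeiu formula writes $\psi$ as $G(1_{B_2}U\psi)$ plus a Cauchy integral over $\partial B_2$. The Cauchy integral is uniformly bounded in $C^1(\bar B_1)$. Hence, on $B_1$,
$$|\psi(z)|\le C+\frac{C\sqrt\varepsilon}{\varepsilon+|z|}+\frac\eta{2\pi}\int_{B_1}\frac{|\psi(\zeta)|}{|\zeta||z-\zeta|}\,dA(\zeta).$$
Let $S$ be the supremum over $B_1$ of $|\psi|/(\varepsilon^{1/4}|z|^{-3/4}+|z|^{-1/4})$. It is finite, and the inequality gives $S\le C+S/2$. Together with $|\psi|\le C\varepsilon^{-1/2}$, this yields
$$|U\psi|\le C\varepsilon^{3/4}(\varepsilon+|z|)^{-9/4}+C|z|^{-3/4}.$$
For $\theta>2$, the convolution of $(1+|z|)^{-\theta}$ with $|z|^{-1}$ is at most $C/(1+|z|)$. Also, the convolution of $1_{B_1}|z|^{-3/4}$ with $|z|^{-1}$ is bounded. A second use of the Cauchy–Pompeiu formula gives (a) on $B_1$.

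**Step 2: an upper bound from dilation invariance.** Fix $K\ge1$. Below, constants $C$ do not depend on $K$, and $o(\cdot)$ refers to $n\to\infty$ with $K$ fixed. Put
$$r=K\sqrt\varepsilon,\quad \phi=1_{B_r}\psi,\quad \Phi=U\phi,\quad \psi^{\rm in}=G\Phi,\quad \psi^{\rm out}=\psi-\psi^{\rm in},$$
and
$$\kappa=\big((1-T)\phi,\phi\big)_{L^2(U)}=\int\langle\Phi,\psi^{\rm out}\rangle .$$
By (a), $|\Phi|\le C\varepsilon^{3/2}(\varepsilon+|z|)^{-3}+C$ on $B_r$. It follows that
$$|\psi^{\rm in}|\le\frac{C\sqrt\varepsilon}{\varepsilon+|z|}+Cr,\qquad \big\||z|\Phi\big\|_{L^{6/5}}\le C(\varepsilon^{7/6}+r^{8/3})=o(\varepsilon). \tag{6.3}$$
It also follows that
$$\varepsilon^{-1/2}\Phi\ \text{ is bounded in }L^1\text{ and converges weakly to }a\,\delta_0. \tag{6.4}$$

On $B_2\setminus B_r$ we have $|U\psi|\le C$. The Cauchy–Pompeiu formula and the Calderón–Zygmund inequality therefore bound $\psi^{\rm out}$ in $W^{1,6}(B_1)$. So $\psi^{\rm out}$ converges uniformly on $\bar B_1$ to a continuous spinor $\psi_\infty$. Away from $0$ this is the limit of $\psi_n$, so it does not depend on $K$. By (6.3),
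$$|\psi|\le C/K+|\psi_\infty(0)|+o(1)\qquad\text{on }\partial B_r. \tag{6.5}$$

The function
$$t\mapsto\int\big\langle\Phi(z),t^{1/2}\psi^{\rm in}(tz)\big\rangle=\iint\big\langle\Phi(z),E(t^{1/2}z-t^{-1/2}\zeta)\Phi(\zeta)\big\rangle$$
is invariant under $t\mapsto1/t$, by the symmetry of the kernel. So its derivative at $t=1$ vanishes:
$$\int\big\langle\Phi,(z\cdot\nabla+\tfrac12)\psi^{\rm in}\big\rangle=0 .$$
On $B_r$ we have $\langle\Phi,(z\cdot\nabla+\frac12)\psi\rangle=\frac14H\operatorname{div}(|\psi|^4z)$. Therefore
$$\frac\kappa2=\frac r4\int_{\partial B_r}H|\psi|^4-\frac14\int_{B_r}(z\cdot\nabla H)|\psi|^4-\int\langle\Phi,z\cdot\nabla\psi^{\rm out}\rangle .$$

The last term is $o(\varepsilon)$, by (6.3) and the $W^{1,6}$ bound. The middle term is also $o(\varepsilon)$. Indeed, by (a), dominated convergence and $r^3=o(\varepsilon)$,
$$\frac1\varepsilon\int_{B_r}(z\cdot\nabla H)|\psi|^4\to\int_{\mathbb C}\big(\zeta\cdot\nabla H_\infty(0)\big)|\Psi|^4 ,$$
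and this integral vanishes because $|\Psi|$ is radial. With (6.5) we obtain
$$\limsup\frac\kappa\varepsilon\le CK^2\big(K^{-1}+|\psi_\infty(0)|\big)^4. \tag{6.6}$$

**Step 3: a lower bound from admissibility.** We have $0\le1-T\le2$, and $(1-T)\phi=-\psi^{\rm in}$ outside $B_r$. Hence
$$\kappa\ge\tfrac12\|(1-T)\phi\|_{L^2(U)}^2\ge\tfrac12\int_{|z|>r}U|\psi^{\rm in}|^2 .$$
By (6.4), $\varepsilon^{-1/2}\psi^{\rm in}\to E(z)a$ locally uniformly on $\mathbb C\setminus\{0\}$. So for every compact $\Omega\subset\mathbb C\setminus\{0\}$,
$$\limsup\int_\Omega\frac{U_n}{|z|^2}\le CK^2\big(K^{-1}+|\psi_\infty(0)|\big)^4,$$
with $C$ independent of $\Omega$.

Taking $K=1$ shows that $\int_{B_1}|\psi_\infty|^2|z|^{-2}<\infty$. By continuity, $\psi_\infty(0)=0$. Letting $K\to\infty$ now proves (b). Moreover, (6.6) becomes
$$\limsup\kappa/\varepsilon\le C/K^2. \tag{6.7}$$

**Step 4: proof of (6.2).** Let $\delta_n\le1$ be the largest radius such that $|z|U_n\le\eta$ for $R\varepsilon_n\le|z|\le\delta_n$. Since $|\zeta|P(\zeta)\le\eta/2$ for $|\zeta|\ge R$, we have $\delta_n/\varepsilon_n\to\infty$.

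The dilated weights $\delta_nU_n(\delta_nz)$ satisfy all the hypotheses of Steps 1–3. By (b) and interior estimates, they tend to zero uniformly on $|z|=1$. If $\delta_n<1$, however, their maximum on that circle equals $\eta$. So $\delta_n=1$ for large $n$.

**Step 5: proof of (c).** Suppose that $z_*'\ne z_*$ is a second isolated peak, with corresponding $\varepsilon',\phi',\kappa',a'$. The supports of $\phi$ and $\phi'$ are eventually disjoint. For each unit quaternion $q$, the Cauchy–Schwarz inequality for the nonnegative operator $1-T$ gives
$$(T\phi,\phi'q)_{L^2(U)}^2\le\kappa\kappa'.$$
Divide by $\varepsilon\varepsilon'$, and use (6.4) and (6.7) at both peaks. This gives
$$\langle E(z_*'-z_*)a,\ a'q\rangle^2\le C/K^4 .$$
Choose $q$ so that the left side is positive, and let $K\to\infty$. This is a contradiction. ∎

### 6.2 Proof of Theorem 4

Put $U_n=H_n|\psi_n|^2$. Since $\lambda_1(U_n)=1$, we have $\max U_n\ge1$. If $U_n$ is bounded on $S^2$, then $\psi_n$ converges uniformly to a nontrivial solution. Its weight is admissible and positive almost everywhere, so Corollary 3.2 gives (i).

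Assume now that $U_n(p_n)=\max U_n\to\infty$ and $p_n\to p$. Let $d$ denote spherical distance.

**Claim.** *For large $n$, we have $d(x,y)\min\{U_n(x),U_n(y)\}<3$ for all $x,y\in S^2$.*

Suppose not. Choose a violating pair $x_n,y_n$ whose distance $d_n$ is least. We select charts as follows.

* If $d_n$ stays away from $0$, use a fixed stereographic chart containing the limits of $x_n$, $y_n$ and $p_n$. By minimality of $d_n$, the inequality in (3.3) holds uniformly in $n$ on a neighbourhood of each point.
* If $d_n\to0$, use the chart centred at the midpoint of $x_n$ and $y_n$, rotated and dilated so that these points are $\pm1$. The round length element is $2s_n|dz|/(1+s_n^2|z|^2)$, where $d_n=4\arctan s_n$. By minimality, (3.3) holds on $\mathbb C$ with $C=5$. Also $\liminf U_n(\pm1)\ge3/2$, and $H_n$ tends to a constant in $C^1_{loc}$.

In both cases, $x_n$ and $y_n$ have distinct limits in the chart, and $U_n$ is bounded below at these points.

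Suppose that $U_n\to\infty$ along points tending to some $z_*\in\mathbb C$. Let $z_n$ maximize $U_n$ on a small closed disc about $z_*$. By (3.3), $U_n\le C/|z-z_n|$ on that disc. Hence $z_n\to z_*$, and $z_*$ is an isolated peak.

One of $x_n,y_n$ has a limit different from $z_*$. By Proposition 6.1(c) and the argument just given, $U_n$ is bounded near that limit. By (b) and interior estimates, $U_n$ tends to zero uniformly there. This contradicts the lower bound.

So $U_n$ is locally bounded in the chart. This excludes the first case, where the chart contains $p$. In the second case, Lemma 3.3 gives
$$U_n\to\frac{2\varepsilon}{\varepsilon^2+|z-z_0|^2}\le\frac1{|z-z_0|}.$$
The limit is at most $1$ at one of the points $\pm1$. This contradiction proves the claim.

**The profile.** By the claim, $U_n\le3/d(\cdot,p_n)$ on $S^2$. In the chart centred at $p_n$, the origin is therefore an isolated peak. Proposition 6.1(b) and interior estimates give $U_n\to0$ locally uniformly on $S^2\setminus\{p\}$. Together with (a), this yields
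$$\limsup_n\int_{|z|\ge R\varepsilon_n}U_n^2\le C/R^2\qquad\text{for all }R\ge1 .$$

Let $\Psi_n$ be the pullback of $\psi_n$ by $\tau_{p_n,\varepsilon_n}$, and let $\tilde U_n$ be its weight. We know that $\Psi_n\to\Psi$ locally uniformly on $\mathbb C$. In the coordinate $1/z$, the norm $\|\tilde U_n\|_{L^2}$ on a small fixed disc about the remaining point is as small as we wish. For a cutoff $\chi$ supported in that disc, the Hardy–Littlewood–Sobolev inequality gives
$$\|\chi\Psi_n\|_8\le C\|D(\chi\Psi_n)\|_{8/5}\le\tfrac12\|\chi\Psi_n\|_8+C .$$
So $\Psi_n$ is bounded in $L^8$, and then in $W^{1,8/3}$, near that point. Thus $\Psi_n\to\Psi$ uniformly on $S^2$. On $S^2$ we have $|\Psi|^2\equiv1/H(p)$, which proves (6.1).

**The location of $p$.** We stay in the chart centred at $p_n$. Multiply (2.3) by $1$ and by $z$, and integrate over $\mathbb C$. Since $Q=O(|z|^{-4})$, we obtain the identities of [AHO]:
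$$\int\nabla h_n\,|\psi_n|^4=0,\qquad \int(z\cdot\nabla h_n)\,|\psi_n|^4=0 .$$
By (6.1), $\int|z||\psi_n|^4=O(\varepsilon_n)$. So the first identity gives $\nabla h_n(0)=O(\varepsilon_n)$.

In the second identity, the region $|z|>\delta$ contributes $O_\delta(\varepsilon_n^2)$. On $|z|\le\delta$ we expand $\nabla h_n$ to first order. The term $z\cdot\nabla h_n(0)$ contributes $O(\varepsilon_n^2)$. By (6.1), the rest contributes
$$\big(c\,\Delta h(p)+o(1)+O(\omega(\delta))\big)\,\varepsilon_n^2\log(1/\varepsilon_n),$$
where $c>0$ and $\omega$ is a common modulus of continuity of the $\nabla^2h_n$. Letting $n\to\infty$ and then $\delta\to0$ gives $\Delta h(p)=0$. Thus $V_h(p)=0$. ∎

## 7. Proof of Theorem 2

### 7.1 A scalar equation

Let $\mathcal X=C(S^2)/\mathbb R$. By Corollary 3.2, the normalized squared length $\rho(U)$ of a first eigenspinor is well defined and positive for every continuous $U>0$. So we can define
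$$\Lambda:\mathcal X\to\mathcal X,\qquad \Lambda(w)=w-\log\rho(e^w).$$
By Lemma 4.1, $\Lambda$ is smooth. By (4.1), $d\Lambda(0)=L$.

Rescaling the eigenspinor shows that $\Lambda(w)=\log H$ in $\mathcal X$ exactly when $w$ is the class of $\log(H|\psi|^2)$ for a principal solution $\psi$. By Section 2, it suffices to solve this equation.

The map $I-\Lambda$ is compact. Indeed, let $w_n$ be bounded. Then the weights $\lambda_1(e^{w_n})e^{w_n}$ are bounded above and away from zero. A subsequence converges weak-$*$ to a positive admissible weight, and the normalized eigenspinors converge uniformly to a nontrivial solution. This solution has no zeros by Corollary 3.2. Hence $\log\rho(e^{w_n})$ converges uniformly. Leray–Schauder degree therefore applies to $\Lambda$.

For every conformal diffeomorphism $\tau$ of $S^2$,
$$\Lambda(w\circ\tau+\log|d\tau|)=\Lambda(w)\circ\tau. \tag{7.1}$$
For $0<\varepsilon\le1$, put $\xi=\frac{1-\varepsilon^2}{1+\varepsilon^2}\,p$, and write $\tau_\xi=\tau_{p,\varepsilon}$ and $\mathcal B_\xi=\mathcal B_{p,\varepsilon}$. By Lemma 3.3, the zeros of $\Lambda$ are exactly the classes
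$$w_\xi=\log|d\tau_\xi^{-1}|=-\log(1-\xi\cdot x),\qquad|\xi|<1 .$$

In both cases of the theorem we use the homotopy $H_t=1+t(H-1)$.

### 7.2 Case (b)

By (7.1), $\Lambda$ preserves the subspace $\mathcal X^\Gamma$ of invariant functions. Alternative (ii) of Theorem 4 cannot occur when $|\psi_n|$ is invariant, because $\Gamma$ would fix the unique concentration point $p$. So the invariant solutions of $\Lambda(w)=\log H_t$ are bounded, uniformly for $t\in[0,1]$.

At $t=0$ the only invariant solution is $w=0$. The operator $L$ is injective on $\mathcal X^\Gamma$, since no nonzero linear function is invariant. The degree is therefore $\pm1$, and there is a solution at $t=1$.

### 7.3 Case (a)

Apply Theorem 4 with $h_n=H$. Since $V_H$ has no zeros, all solutions of $\Lambda(w)=\log H_t$ with $0<t\le1$ lie in one open ball $\mathcal U\subset\mathcal X$. So $\deg(\Lambda,\mathcal U,\log H_t)$ does not depend on $t\in(0,1]$. We compute it for small $t$.

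As $t\to0$, the solutions accumulate only at zeros $w_\xi\in\overline{\mathcal U}$. These satisfy $|\xi|\le R_0$ for some $R_0<1$. Choose $R\in(R_0,1)$ close to $1$. By (4.6), multiplying the tangential and normal components of $\mathcal B_\xi(H)$ by $1/\varepsilon$ and $1/(2\sigma)$ gives $V_H(p)+o(1)$. So on $|\xi|=R$, the map $\xi\mapsto\mathcal B_\xi(H)$ has no zeros and has the same degree as $V_H$.

Let $\mathcal X_0=\{v\in\mathcal X:\operatorname{av}(vx)=0\}$, and identify $\mathcal X$ with $\mathbb R^3\times\mathcal X_0$. The map $\xi\mapsto\operatorname{av}(w_\xi x)$ has the positive definite Jacobian $\operatorname{av}\big(xx^T/(1-\xi\cdot x)\big)$ on the unit ball. Hence
$$\Theta(\xi,v)=w_\xi+v,\qquad|\xi|<1,\ v\in\mathcal X_0,$$
is a diffeomorphism onto an open subset of $\mathcal X$. For $|\xi|\le R$ it is a compact perturbation of the identity.

By (7.1), the range of $d\Lambda(w_\xi)$ is $\ker\mathcal B_\xi$. Its kernel is three-dimensional, so it is spanned by the $\xi$-derivatives of $w_\xi$ and is complementary to $\mathcal X_0$. Therefore
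$$A_\xi(b,v)=(b\cdot x)\circ\tau_\xi^{-1}+d\Lambda(w_\xi)v$$
defines a norm-continuous family of isomorphisms $\mathbb R^3\times\mathcal X_0\to\mathcal X$. Each is a compact perturbation of the identity, and the first component of $A_\xi^{-1}$ is $3\mathcal B_\xi$.

Uniformly for $|\xi|\le R$ and small $v$ and $t$, Taylor's formula gives
$$\mathcal G_t(\xi,v):=A_\xi^{-1}\big(\Lambda(w_\xi+v)-\log H_t\big)=\big(-3t\,\mathcal B_\xi(H),\ v+O(t)\big)+O(t^2+\|v\|^2).$$
For small $t$, every solution is $\Theta(\xi,v)$ with $|\xi|<R$ and $\|v\|=o(1)$. The second component then gives $\|v\|=O(t)$. So all solutions lie in $\Theta(\Omega_t)$, where
$$\Omega_t=\{|\xi|<R,\ \|v\|<t^{2/3}\}.$$

The straight-line homotopy from $\mathcal G_t$ to $(-3t\mathcal B_\xi(H),v)$ has no zeros on $\partial\Omega_t$. Indeed, its first component has size at least $ct$ when $|\xi|=R$, and its second has size at least $t^{2/3}/2$ when $\|v\|=t^{2/3}$.

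The change of variables $\Theta$ changes the degree at most by a sign. The same holds for the factor $A_\xi^{-1}$, which can be deformed to $A_0^{-1}$ through $A_{s\xi}^{-1}$ without changing the zero set. By excision and the product formula,
$$\deg(\Lambda,\mathcal U,\log H)=\pm\deg(V_H/|V_H|)\neq0 .$$
So a principal solution exists, and Theorem 2 is proved. ∎

Finally we verify (1.1). The fixed points of $V_H/|V_H|$ are the critical points of $H$ at which $\Delta H<0$. If $H$ is Morse, such a point $p$ has fixed point index $(-1)^{\operatorname{ind}p}$. By the Lefschetz formula, the sum in (1.1) equals $1+\deg(V_H/|V_H|)$.
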